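\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Abb}{\mathbb{A}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\gen}[1]{\langle #1 \rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{theorem*}{Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
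\numberwithin{equation}{section}

\title{A Torelli theorem for zero-cycles on varieties of positive geometric genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that every smooth projective complex variety of dimension at least two and positive geometric genus is determined among such varieties, up to conjugation and isogeny, by its abstract Chow group of zero-cycles together with the classes of points.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In settling a conjecture of Bogomolov, Korotiaev and Tschinkel~\cite{BKT}, Zilber~\cite{Zilber} recovered a curve from its Jacobian without using any topology or algebraic structure on the latter.
Over $\Cbb$, his result reads as follows.

\begin{theorem*}
  Let $X$ and $Y$ be smooth projective complex curves of genus at least two.
  Every group isomorphism $\CH_0(X) \cong \CH_0(Y)$ which matches the classes of points is induced by a field automorphism $\sigma$ of $\Cbb$ and an isomorphism $X^\sigma \cong Y$.
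\end{theorem*}

We solve the corresponding problem in higher dimension, for \emph{all} varieties of positive geometric genus.
Castle and Hasson~\cite{CastleHasson} have extended Zilber's theorem to subvarieties of semiabelian varieties (see also~\cite{CDH}).
Their result concerns only the Albanese quotient of $\CH_0$, which is trivial for simply connected varieties.
The full group is infinite-dimensional~\cite{Mumford,Roitman}, and rational equivalence is only a \emph{countable union} of algebraic conditions, so the trichotomy theorems behind~\cite{Zilber,CastleHasson} do not apply to it.
Moreover, infinitely many points may share one class.
An isomorphism of Chow groups therefore gives no map on points, which is what the reconstruction theorems of Koll\'ar--Lieblich--Olsson--Sawin~\cite{KLOS} and Castle--O'Gorman~\cite{CO} start from.

\subsection{Main results}

For a smooth connected projective complex variety $X$, put
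\[ A_X := \CH_0(X) \otimes \Qbb, \qquad S_X := \{ [x] \mid x \in X(\Cbb) \} \subset A_X. \]
We regard $(A_X,S_X)$ as an abstract vector space with a distinguished subset.
Any isomorphism of integral Chow groups matching the classes of points gives an isomorphism of these pairs.

Two operations leave the pair unchanged.
The first is conjugation by a field automorphism $\sigma$ of $\Cbb$, which gives $\sigma_* : A_X \cong A_{X^\sigma}$.
For the second, define a \emph{Chow isogeny} between $X$ and $Y$ to be a smooth connected projective variety $Z$ with surjective generically finite morphisms
\[ X \xleftarrow{\ p\ } Z \xrightarrow{\ q\ } Y \]
such that $p_*$ and $q_*$ have the same kernel in $A_Z$.
It induces an isomorphism $(A_X,S_X) \cong (A_Y,S_Y)$.
Birational maps are examples, and so is the quotient map of a K3 surface by a symplectic involution~\cite{VoisinK3}.
Our main theorem says that there are no other operations; Theorem~\ref{theorem:main} is the precise form.

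\begin{maintheorem}\label{maintheorem:A}
  Let $X$ and $Y$ be smooth connected projective complex varieties of dimension at least two, each with a nonzero holomorphic form of top degree.
  The following are equivalent:
  \begin{enumerate}
    \item The pairs $(A_X,S_X)$ and $(A_Y,S_Y)$ are isomorphic.
    \item For some $\sigma \in \Aut(\Cbb)$, there is a Chow isogeny between $X^\sigma$ and $Y$.
  \end{enumerate}
  Every isomorphism as in (1) differs from one induced by data as in (2) by a homomorphism with countable image.
  This homomorphism is zero if $Y$ is a surface or if the canonical map of $Y$ is generically finite.
\end{maintheorem}

In particular, the abstract pair remembers Hodge structures.
Write $\HH^i_\tr(X)$ for the smallest rational Hodge substructure of $\HH^i(X,\Qbb)$ whose complexification contains $\HH^{i,0}(X)$.

\begin{maintheorem}\label{maintheorem:B}
  Assume that the conditions of Theorem~\ref{maintheorem:A} hold, and let $\sigma$ be as in (2). Then:
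  \begin{enumerate}
    \item One has $\dim X = \dim Y$, and $\HH^i_\tr(X^\sigma) \cong \HH^i_\tr(Y)$ as Hodge structures for all $i$.
    \item The canonical images of $X^\sigma$ and $Y$ are projectively equivalent.
    \item If, on both varieties, a very general point is the only point in its class, then $X^\sigma$ and $Y$ are birational.
  \end{enumerate}
\end{maintheorem}

No positivity of the canonical bundle is assumed.
The theorems thus cover Calabi--Yau, hyperk\"ahler and abelian varieties of every dimension at least two, and every surface with $p_g>0$.
Some hypothesis is necessary: the surfaces $C \times \Pbb^1$, with $C$ an elliptic curve, all have isomorphic pairs.
We do not treat varieties whose holomorphic forms all have degree less than the dimension.

\subsection{About the proof}

As in the reconstruction of function fields from Milnor K-theory by Bogomolov--Tschinkel~\cite{BT} and Topaz~\cite{Topaz}, the main task is to detect \emph{algebraic dependence}.
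We rely on three known results:
\begin{enumerate}
  \item The theory of families of zero-cycles and holomorphic forms, due to Mumford~\cite{Mumford} and Roitman~\cite{Roitman}.
  \item The simplicity of the variable part of the Jacobian of a generic curve section.
  \item The theorem of Evans and Hrushovski~\cite{EH} that algebraic dependence determines a field. It plays the same role here as in~\cite{Topaz}.
\end{enumerate}
There are two new steps.
In Section~\ref{section:finiteness}, we show that adjoining one transcendental on the side of $X$ costs a bounded number of transcendentals on the side of $Y$, compatibly with composita.
In Section~\ref{section:dependence}, we turn this into a finite-dimensional module over a subfield of $\Cbb$, and use Abel's theorem on curve sections to show that the module is a line.

\section{Zero-cycles}\label{section:zero-cycles}

In this section, $X$ is a smooth connected projective complex variety of dimension $n \geq 2$, and $\omega$ is a nonzero holomorphic $n$-form on $X$.
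We write $A := A_X$ and $S := S_X$, and let $S_g$ be the set of sums of $g$ elements of $S$.

Embed $X$ in $\Pbb^r$ by a power, at least the third, of a very ample line bundle.
A \emph{curve section} is a smooth curve cut out on $X$ by $n-1$ hyperplanes.
Curve sections are irreducible of a fixed genus $g_X$, and we take the power so large that
\[ d := g_X - \dim \Pic^0(X) \geq 2. \]

Let $k \subset \Cbb$ be a countable algebraically closed field over which $X$, $\omega$ and the embedding are defined.
Unless stated otherwise, a \emph{field} is a countable algebraically closed subfield of $\Cbb$ containing $k$.
We write $E\gen{c}$ for the smallest field containing $E$ over which $c$ is defined, and $E_1E_2$ for the smallest field containing $E_1$ and $E_2$.
\emph{Independent} means algebraically independent.
A field is \emph{large} if it has infinite transcendence degree over $k$.
Finally, put $G_E := \Aut(\Cbb|E)$.

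\subsection{Fields of definition}

A subset of a complex variety is \emph{c-closed} if it is a countable union of closed subvarieties.
Its \emph{components} are the maximal irreducible closed subvarieties that it contains.
An irreducible complex variety is not a countable union of proper closed subvarieties, and this has the following standard consequences:
\begin{enumerate}
  \item A $G_E$-stable c-closed subset of an $E$-variety contains the $E$-locus of each of its points. Hence its components are defined over $E$.
  \item Every subset of a variety lies in a smallest c-closed subset, by Noetherian induction.
  \item A c-closed subgroup of an abelian variety is a countable union of cosets of an abelian subvariety, its \emph{identity component}.
\end{enumerate}
Recall also that the abelian subvarieties of an abelian variety over $E$ are defined over $E$.

\begin{fact}[{\cite{Mumford,Roitman}; see~\cite[Lemma 3.2]{VoisinChow} and~\cite[Ch.~10]{VoisinHodge}}]\label{fact:mumford}
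  Let $T$ be a smooth projective variety and $\Gamma \in \CH^n(T \times X) \otimes \Qbb$.
  The set of $t \in T$ with $\Gamma_*[t]=0$ is c-closed.
  If it is all of $T$, then $\Gamma^*$ annihilates the holomorphic forms on $X$.
\end{fact}

In particular, a condition of the form $\sum m_i[x_i] \in a + S_g$ or $\sum m_i [x_i] \in S_g - S_g$ is c-closed in the points $x_i$.

Let $A(E) \subset A$ be the span of the classes of points of $X(E)$.
It is countable, and it is fixed by the natural action of $G_E$ on $A$.
For related uses of this action, see~\cite{Rovinsky,GG}.

\begin{lemma}\label{lemma:definition}
  For each $a \in A$ there is a field $k\gen{a}$, of finite transcendence degree over $k$, such that the following are equivalent for all fields $E$:
  \begin{enumerate}
    \item One has $k\gen{a} \subset E$.
    \item One has $a \in A(E)$.
    \item The orbit $G_E \cdot a$ is countable.
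  \end{enumerate}
\end{lemma}
\begin{proof}
  Write $a = \sum_{i=1}^s m_i[x_i]$ and define $f : X^s \to A$ by $f(z) = \sum m_i[z_i]$.
  Choose a component $Z$ of $f^{-1}(a)$ and put $k\gen{a} := k\gen{Z}$.
  If (1) holds, then $Z$ has an $E$-point, which gives (2).
  If (2) holds, then $a$ is fixed by $G_E$, so $f^{-1}(a)$ is $G_E$-stable; this gives (1) and (3).
  If (3) holds, then $f^{-1}(G_E \cdot a)$ is c-closed and $G_E$-stable, so it has an $E$-point.
  The orbit therefore meets $A(E)$, and (2) follows.
\end{proof}

\subsection{Bounded sets}

For an irreducible curve $C \subset X$, let $J_C \subset A$ be the group generated by differences of classes of points of $C$.
It is the image of the Jacobian of the normalization of $C$, so it is a $\Qbb$-subspace.
If $C$ has geometric genus $g$ and $x \in C$, then by Riemann--Roch
\begin{equation}\label{equation:jacobi}
  J_C + g[x] = \{ [z_1] + \cdots + [z_g] \mid z_i \in C \} \subset S_g.
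\end{equation}

Let $B(E) \subset A$ be the span of the classes of all complex points lying on curves defined over $E$.
It is a countable union of sets $a + J_{C_1} + \cdots + J_{C_s}$ with $a \in A(E)$ and $C_i$ defined over $E$.
Hence the points whose class lies in a given coset of $B(E)$ form a c-closed subset of $X$.

\begin{lemma}\label{lemma:descent}
  If $E_1$ and $E_2$ contain $E$ and are independent over $E$, then $B(E_1) \cap A(E_2) \subset B(E)$.
\end{lemma}
\begin{proof}
  Write an element of the intersection as $a = \sum m_i[z_i]$, where the $z_i$ lie on a possibly reducible curve $C$ defined over $E_1$.
  Let $T$ be the $E$-locus of $C$ in the Hilbert scheme of $X$.
  Consider the set of $t \in T$ such that $a = \sum m_i[z_i']$ for some points $z'_i$ of the curve $C_t$.
  It is c-closed and $G_{E_2}$-stable, and it contains a point generic over $E_2$.
  So it is all of $T$, and we conclude by taking $t \in T(E)$.
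\end{proof}

The next argument is in the spirit of Roitman's work on finite-dimensionality~\cite{Roitman}.

\begin{lemma}\label{lemma:bounded}
  Let $\Sigma \subset X$ be a subset such that the differences $[z]-[z']$, for $z,z' \in \Sigma$, generate a group contained in $S_g - S_g$ for some $g$.
  Then $[\Sigma] \subset B(E)$ for some field $E$.
  If $\Sigma$ is $G_E$-stable, then this holds for the given $E$.
\end{lemma}
\begin{proof}
  The hypothesis passes to the smallest c-closed set containing $\Sigma$, by varying one point of a sum of differences at a time.
  So it suffices to treat an irreducible subvariety $\Sigma$ defined over $E$.

  Take irreducible curves $C_1,\ldots,C_s \subset \Sigma$, defined over a field $E_1 \supset E$.
  Let $J$ be the product of the Jacobians of their normalizations, and let $J_0$ be the identity component of the kernel of $J \to A$.
  Let $p \in J$ be generic over $E_1$.
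  Its image in $A$ lies in $S_g-S_g$, hence in $A(E_2)$ for some $E_2 \supset E_1$ with $\trdeg(E_2|E_1) \leq 2gn$.
  The image of $p$ in $J/J_0$ then has countable $G_{E_2}$-orbit, so it is defined over $E_2$.
  Thus $\dim J/J_0 \leq 2gn$.

  Choose the curves so that $\dim J/J_0$ is maximal.
  Adding a further curve $C \subset \Sigma$ then does not enlarge $\sum J_{C_i}$, so this sum contains $J_C$.
  Any two points of $\Sigma$ lie on an irreducible curve in $\Sigma$, so $[\Sigma] \subset B(E_1)$.
  If $z \in \Sigma$ is generic over $E_1$, then Lemma~\ref{lemma:descent}, applied to $E_1$ and $E\gen{z}$, gives $[z] \in B(E)$.
  This condition on $z$ is c-closed and $G_E$-stable, so it holds on all of $\Sigma$.
\end{proof}

\begin{lemma}\label{lemma:intersection}
  Let $E_0$ and $E_1$ be fields.
  Assume that $E_1$ and $\tau E_1$ are independent over $k$ for some $\tau \in G_{E_0}$.
  Then $B(E_0) \cap B(E_1)$ has countable image in $A/B(k)$.
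\end{lemma}
\begin{proof}
  For $i=0,1$, let $J_i$ be a finite product of Jacobians of normalized $E_i$-curves in $X$, with image $B_i \subset A$.
  It suffices to show that $B_0 \cap B_1$ has countable image in $A/B(k)$.

  The pairs in $J_0 \times J_1$ with equal images in $A$ form a c-closed subgroup.
  The projections $N_i \subset J_i$ of its identity component are abelian subvarieties, so $N_i$ is defined over $E_i$.
  They have the same image $N \subset A$, and $N$ has countable index in $B_0 \cap B_1$.
  Since $\tau N_0 = N_0$, we have $\tau N = N$.
  Thus $N$ is also the image of $\tau N_1$, which is defined over $\tau E_1$.

  Let $p \in \tau N_1$ be generic over $E_1(\tau E_1)$.
  The field $(\tau E_1)\gen{p}$ is independent from $E_1$ over $k$, and $N \subset B(E_1)$.
  By Lemma~\ref{lemma:descent}, the image of $p$ lies in $B(k)$.
  Such points $p$ generate $\tau N_1$, so $N \subset B(k)$.
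\end{proof}

\subsection{Holomorphic forms}

Put $\Omega := \Omega^1_{\Cbb|k}$, and let $\Omega_E \subset \Omega$ be the $\Cbb$-span of the differentials of elements of $E$.
One has $\dim \Omega_E = \trdeg(E|k)$, and $du \in \Omega_E$ if and only if $u \in E$.
Pulling $\omega$ back along a point $x \in X(\Cbb)$ gives an element $\omega(x) \in \bigwedge^n \Omega$.
If $x$ is generic over $k$, then $\omega(x)$ spans the line $\bigwedge^n \Omega_{k\gen{x}}$.
Otherwise $\omega(x)=0$.

\begin{lemma}\label{lemma:form}
  The rule $[x] \mapsto \omega(x)$ defines a linear map $\omega : A \to \bigwedge^n\Omega$ which vanishes on $B(k)$.
  If $x \in X$ is generic over $k$, then:
  \begin{enumerate}
    \item One has $k\gen{[x]} = k\gen{x}$.
    \item Only countably many $z \in X$ satisfy $\omega(z) = \omega(x)$.
    \item If $[x] \in B(E)$, then $\trdeg(E\gen{x}|E) \leq 1$.
  \end{enumerate}
  Furthermore, if $E$ is large and $A(E) \subset A(E_1)$, then $E \subset E_1$.
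\end{lemma}
\begin{proof}
  A relation $\sum m_i[x_i]=0$ holds on the whole $k$-locus of $(x_i)_i$.
  Fact~\ref{fact:mumford}, applied to a resolution of that locus, gives $\sum m_i\omega(x_i)=0$.
  So $\omega$ is well defined.
  It maps $A(E)$ into $\bigwedge^n\Omega_E$ and $B(E)$ into $\bigwedge^{n-1}\Omega_E \wedge \Omega$.
  The latter space is zero for $E=k$, because $n \geq 2$.
  A nonzero decomposable $n$-vector determines its $n$-plane, and assertions (1)--(3) follow.
  The last assertion follows from (1), since every element of a large field $E$ lies in $k\gen{x}$ for some $x \in X(E)$ generic over $k$.
\end{proof}

\subsection{Curve sections}\label{subsection:sections}

We will move points in the usual way.
Let $F$ be a field and $x \in X$.
Take a curve section $C$ through $x$, generic among such over $F\gen{x}$, and take independent generic points $y_0,\ldots,y_g$ of $C$ over $F\gen{x,C}$, where $g=g_X$.
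The divisor $\sum y_i - x$ is linearly equivalent to a unique effective divisor $z_1+\cdots+z_g$, so
\begin{equation}\label{equation:moving}
  [x] = [y_0] + \cdots + [y_g] - [z_1] - \cdots - [z_g].
\end{equation}
The tuples $(y_1,\ldots,y_g)$ and $(z_1,\ldots,z_g)$ generate the same field over $F\gen{x,C,y_0}$, so all the points on the right are generic in $X$ over $F$.
In particular, if $\trdeg(E|F)$ is infinite, then $A(E)$ is spanned by the classes of those points of $X(E)$ which are generic over $F$.

For a curve section $C$, let $Q_C$ be the cokernel of the restriction map $\Pic^0(X) \to \Jac(C)$.
It has dimension $d$ and is generated by $C$, so the sum map $C^d \to Q_C$ attached to a base point is surjective and generically finite.
The composite $\Pic^0(X) \to \Jac(C) \to A$ is intersection with a power of the hyperplane class.
It does not depend on $C$, so its image lies in $B(k)$.

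\begin{fact}[{see~\cite[\S 10.2]{VoisinHodge}}]\label{fact:simple}
  If $C$ is a curve section generic over $k$, then $Q_C$ is a simple abelian variety.
\end{fact}

Indeed, $C$ is a generic hyperplane section of a smooth surface, and $\HH^1(Q_C)$ is its vanishing cohomology.
The monodromy group is Zariski dense in the symplectic group~\cite[Th\'eor\`eme 5.10]{Deligne}, so its subgroups of finite index act irreducibly.

\begin{lemma}\label{lemma:tight}
  Let $C$ be a curve section which is generic over $k$ and defined over $E$.
  Let $y_1,\ldots,y_d \in C$ be independent generic points over $E$.
  Suppose that $z_1,\ldots,z_d \in X$ satisfy
  \[ [z_j] \in B(E), \qquad \textstyle\sum [z_j] \equiv \sum [y_j] \pmod{B(k)}. \]
  Then all the $z_j$ are defined over $E\gen{y_1,\ldots,y_d}$.
\end{lemma}
\begin{proof}
  Regard $C$ as a curve over $E$.
  The form $\omega$ restricts to a section of $\Omega^n_{C|k}$.
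  Write its image in the quotient $\Omega^{n-1}_{E|k} \otimes \Omega^1_{C|E}$ as $\sum \theta_i \otimes \eta_i$, with the $\theta_i$ linearly independent, and view the regular forms $\eta_i$ as invariant forms on $\Jac(C)$.
  For a field $E_1 \supset E$ and a point $p \in \Jac(C)$ with image $a \in A$, we obtain
  \begin{equation}\label{equation:abel}
    \omega(a) \in \textstyle\bigwedge^n \Omega_{E_1} \iff \text{every $\eta_i$ vanishes on the $E_1$-locus of $p$.}
  \end{equation}
  Take $E_1 = E$.
  Since $\omega(y_1) \notin \bigwedge^n\Omega_E$, some $\eta_i$ is nonzero.
  Since $\omega$ vanishes on $B(k)$, every $\eta_i$ vanishes on $\Pic^0(X)$, and hence comes from $Q_C$.

  Now let $E_1$ be generated over $E$ by those $z_j$ which are generic over $k$.
  By Lemma~\ref{lemma:form}(3), each contributes at most one to the transcendence degree.
  We have $\sum\omega(y_j) = \sum \omega(z_j) \in \bigwedge^n\Omega_{E_1}$.
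  By~\eqref{equation:abel}, a nonzero invariant form on $Q_C$ vanishes on the $E_1$-locus $W$ of the image of $(y_1,\ldots,y_d)$.
  It then vanishes on the abelian subvariety generated by $W-W$.
  By Fact~\ref{fact:simple}, $W$ is a point.
  So the $y_j$ are defined over $E_1$.
  Comparing transcendence degrees, all the $z_j$ are generic over $k$ and $E_1 = E\gen{y_1,\ldots,y_d}$.
\end{proof}

\section{A finiteness result}\label{section:finiteness}

From now on, $X$ and $Y$ are as in Theorem~\ref{maintheorem:A}, and we fix an isomorphism
\[ \phi : (A_X,S_X) \cong (A_Y,S_Y). \]
We apply Section~\ref{section:zero-cycles} to both varieties with the same $k$, and write $A'$, $S'$, $B'$, $\omega'$ for the objects attached to $Y$.

For a curve $C \subset X$, the set of points of $Y$ with class in $\phi[C]$ satisfies the hypothesis of Lemma~\ref{lemma:bounded}, by~\eqref{equation:jacobi}.
So for every field $E$ there is a field $E_1$ with $\phi B(E) \subset B'(E_1)$, and likewise for $\phi^{-1}$.
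Replacing $k$ by the union of an increasing sequence of such fields, we may and do assume that
\begin{equation}\label{equation:base}
  \phi B(k) = B'(k).
\end{equation}

For a field $E$, let $\Phi(E)$ be the smallest field with
\[ \phi A(E) \subset A'(\Phi(E)). \]
It exists by Lemma~\ref{lemma:definition}.
The goal of this section is the following.

\begin{proposition}\label{proposition:finiteness}
  Let $F$ be a large field.
  There is a constant $c$ such that, for all $t \in \Cbb$ and all fields $E \supset F$,
  \[ \Phi(E\gen{t}) = \Phi(E)\,\Phi(F\gen{t}), \qquad \trdeg\big(\Phi(F\gen{t}) \,|\, \Phi(F)\big) \leq c. \]
\end{proposition}

For a field $E'$, put $U_{E'} := \phi^{-1} G_{E'} \phi$.
This is a group of automorphisms of $(A,S)$, and it preserves $B(k)$ by~\eqref{equation:base}.
By Lemma~\ref{lemma:definition}, one has $\phi a \in A'(E')$ as soon as the orbit $U_{E'} \cdot a$ is countable.

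\subsection{Test points}

Let $C \subset X$ be an irreducible curve of geometric genus $g$, and put $N(g) := g+(g+1)n$.
By \emph{test points} for $C$ we mean $N(g)$ points of $C$ which are independent and generic over $k\gen{C}$.
If $C$ is defined over a large field $E$, then it has test points in $C(E)$.

\begin{lemma}\label{lemma:test}
  Let $x_1,\ldots,x_N$ be test points for $C$, and let $E'$ be a field with $\phi[x_i] \in A'(E')$ for all $i$.
  Then
  \[ U_{E'} \cdot [C] \subset B(k\gen{C,x_1,\ldots,x_N}), \qquad \phi[C] \subset B'(E'). \]
\end{lemma}
\begin{proof}
  Let $\Hcal$ be the group of all automorphisms of $(A,S)$ which fix every $[x_i]$.
  Put
  \[ \Theta := \{ b \in A \mid b + J_C + g[x_1] \subset S_g \}. \]
  This set contains $0$ and is stable under translation by $J_C$.
  We claim that it is stable under $\Hcal$.

  Let $b \in \Theta$ and $\alpha \in \Hcal$.
  For all indices $i_1,\ldots,i_g$ we have
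  \[ \alpha b + [x_{i_1}] + \cdots + [x_{i_g}] \in S_g. \]
  In particular $\alpha b \in S_g - g[x_1]$, so $k\gen{\alpha b}$ has transcendence degree at most $(g+1)n$ over $k$.
  Hence some $g$ of the test points remain independent and generic over $k\gen{C,\alpha b}$.
  The condition $\alpha b + \sum [z_j] \in S_g$ is c-closed on $C^g$ and stable under automorphisms fixing that field, so it holds on all of $C^g$.
  By~\eqref{equation:jacobi}, this proves the claim.

  It follows that $\Theta$ is stable under translation by $\alpha J_C$ for all $\alpha \in \Hcal$.
  Therefore $\sum_\alpha \alpha J_C \subset \Theta \subset S_g - S_g$.
  This sum contains all differences of elements of $\Hcal \cdot [C]$.
  Now apply Lemma~\ref{lemma:bounded} to the set of points of $X$ with class in $\Hcal \cdot [C]$, and to the set of points of $Y$ with class in $\phi(\Hcal \cdot [C])$.
  Since $\Hcal$ contains both $U_{E'}$ and the automorphisms induced by $G_{k\gen{C,x_1,\ldots,x_N}}$, we obtain the two assertions.
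\end{proof}

\begin{lemma}\label{lemma:propagate}
  Let $E$ be a large field, $t \in \Cbb$, and $E' \supset \Phi(E)$.
  Let $C \subset X$ be an irreducible curve with test points $x_1,\ldots,x_N$, and put $E_1 := k\gen{C,x_1,\ldots,x_N}$.
  Assume that:
  \begin{enumerate}
    \item One has $\phi[x_i] \in A'(E')$ for all $i$.
    \item The fields $E_1$ and $\tau E_1$ are independent over $k$ for some $\tau \in G_E$.
  \end{enumerate}
  If $x \in C$ is defined over $E\gen{t}$ and is generic in $X$ over $k$, then $\phi[x] \in A'(E')$.
\end{lemma}
\begin{proof}
  The point $x$ also lies on an irreducible curve defined over $E$, and that curve has test points defined over $E$.
  Lemma~\ref{lemma:test}, applied to both curves, gives
  \[ U_{E'} \cdot [x] \subset B(E) \cap B(E_1). \]
  By Lemma~\ref{lemma:intersection}, this orbit meets only countably many cosets of $B(k)$.

  Write $\phi[x]=[y]$, and let $Z \subset Y$ be the $E'$-locus of $y$.
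  By~\eqref{equation:base}, the classes of the points of $Z$ generic over $E'$ lie in countably many cosets of $B'(k)$.
  Each coset defines a c-closed subset of the irreducible variety $Z$, so $[Z]$ lies in a single coset.
  Hence $U_{E'} \cdot [x] \subset [x]+B(k)$.
  Every element of this orbit is therefore the class of a point $z$ with $\omega(z)=\omega(x)$.
  The orbit is countable by Lemma~\ref{lemma:form}(2), and the assertion follows.
\end{proof}

\subsection{A moving grid}

\begin{proof}[Proof of Proposition~\ref{proposition:finiteness}]
  We may assume that $t \notin E$.
  Put $N := N(g_X)$ and $s := N+n+2nr$.
  Choose linear forms $h_i,h_i'$ on $\Pbb^r$, for $1 \leq i \leq s$, whose coefficients lie in $F$ and are independent over $k$.
  Let $H_i$ be the hyperplane $h_i+th_i'=0$, and let $R$ be the set of points of $X$ lying on $n$ of the $H_i$.
  Then $R \subset X(F\gen{t})$, and its cardinality is bounded independently of $t$.

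  Let $E'$ be generated by $\Phi(E)$ and the fields $k\gen{\phi[x]}$ for $x \in R$, and put $P := \phi^{-1}A'(E')$.
  It suffices to prove that $A(E\gen{t}) \subset P$.

  Fix $\tau \in G_E$ with $\tau t \notin E\gen{t}$.
  Call a tuple of points or hyperplanes defined over $E\gen{t}$ \emph{doubly generic} if, together with its $\tau$-conjugate, it forms a generic tuple over $k$.
  The tuple $(H_i)_i$ is doubly generic.

  \smallskip
  \emph{Step 1. If $(L_1,\ldots,L_n)$ is a doubly generic tuple of hyperplanes, then the points of $X \cap L_1 \cap \cdots \cap L_n$ have classes in $P$.}
  The $L_j$ and $\tau L_j$ generate a field of transcendence degree $2nr$ over $k$.
  So at most $2nr$ of the pairs $(H_i,\tau H_i)$ fail to be generic over this field and the preceding pairs.
  Discard these.
  There remain at least $N+n$ hyperplanes $H_i$, which form a doubly generic tuple together with the $L_j$.
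  For a set $I$ of remaining indices, put $H_I := \bigcap_{i \in I} H_i$.

  We show by induction on $j$ that the points of $X \cap L_1 \cap \cdots \cap L_j \cap H_I$ have classes in $P$ whenever $|I|=n-j$.
  For $j=0$, these points lie in $R$.
  For the inductive step, let $|I|=n-j-1$ and consider the curve section
  \[ C := X \cap L_1 \cap \cdots \cap L_j \cap H_I. \]
  Choose $x_i \in C \cap H_i$ for $N$ remaining indices $i \notin I$.
  These are test points for $C$, and their classes lie in $P$ by induction.
  Double genericity gives condition (2) of Lemma~\ref{lemma:propagate}.
  That lemma shows that the points of $C \cap L_{j+1}$ have classes in $P$.

  \smallskip
  \emph{Step 2. The points occurring in Step 1 span $A(E\gen{t})$.}
  Let $c_0$ be a finite tuple from $E\gen{t}$, and let $W$ be an irreducible variety over $k\gen{c_0}$.
  We first note that there is a point $w \in W(E\gen{t})$ such that $(w,\tau w)$ is generic in $W \times \tau W$ over $k\gen{c_0,\tau c_0}$.
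  Indeed, choose a dominant generically finite rational map $W \dashrightarrow \Abb^e$ over $k\gen{c_0}$.
  Choose $a,b \in F^e$ with coordinates independent over $k\gen{c_0,\tau c_0,t,\tau t}$, which is possible because $F$ is large.
  Any $w$ above $a+tb$ will do.

  Now let $x \in X(E\gen{t})$.
  Use this observation to choose first the curve section $C$ through $x$, and then the tuple $(y_0,\ldots,y_g)$, in the construction of~\eqref{equation:moving}.
  If $w$ is one of the points on the right of~\eqref{equation:moving}, then $(w,\tau w)$ is generic in $C \times \tau C$ over $k\gen{x,C,\tau x,\tau C}$, and $(C,\tau C)$ is a generic pair of sections through $x$ and $\tau x$.
  So $w$ is a doubly generic point of $X$.
  Applying the observation once more, to the space of $n$-tuples of hyperplanes through $w$, gives a doubly generic tuple $(L_1,\ldots,L_n)$ through $w$.
\end{proof}

\section{Algebraic dependence}\label{section:dependence}

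Call a field $F$ \emph{stable} if it is large and $\phi A(F) = A'(F)$.
Every field lies in a stable one, by taking the union of an increasing sequence.
For stable $F$, the last assertion of Lemma~\ref{lemma:form} gives $\Phi(F)=F$.
In this section we prove the following.

\begin{theorem}\label{theorem:dependence}
  There are a stable field $F$ and $\sigma \in \Aut(\Cbb)$, with $\sigma F=F$, such that $\phi A(E) = A'(\sigma E)$ for all fields $E \supset F$.
\end{theorem}

\subsection{A homogeneous subfield}

\begin{lemma}\label{lemma:homogeneous}
  There are a stable field $F$, an integer $\rho \geq 1$, and elements $t_0,t_1,\ldots$ independent over $F$, with the following property.
  For every field $E$ of finite transcendence degree over $F$,
  \[ \trdeg(\Phi(E)|F) \leq \rho \cdot \trdeg(E|F), \]
  and equality holds if $E \subset F\gen{t_0,t_1,\ldots}$.
\end{lemma}
\begin{proof}
  For stable $F$, let $\rho_F$ be the maximum of $\trdeg(\Phi(F\gen{t})|F)$ over $t \in \Cbb$.
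  It is finite by Proposition~\ref{proposition:finiteness}.
  Choose $F$ with $\rho := \rho_F$ minimal.
  The same proposition gives the inequality.
  We have $\rho \geq 1$, since otherwise $\phi A \subset A'(F)$, whereas $A'$ is uncountable by Lemma~\ref{lemma:form}(1).

  Having chosen $t_0,\ldots,t_{i-1}$, take a stable field $F_i$ containing $F\gen{t_0,\ldots,t_{i-1}}$.
  By minimality, there is an element $t_i$ such that $\Phi(F_i\gen{t_i}) = F_i\,\Phi(F\gen{t_i})$ has transcendence degree at least $\rho$ over $F_i$.
  Thus the fields $\Phi(F\gen{t_i})$ have transcendence degree $\rho$ over $F$ and are independent over $F$.
  So equality holds for each $F\gen{t_0,\ldots,t_i}$.
  It then holds for each subfield $E \supset F$ of this field, because adjoining one element to $E$ raises the left side by at most $\rho$.
\end{proof}

Fix such data, and put $\bar\Omega := \Omega/\Omega_F$.
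For $E \subset F\gen{t_0,t_1,\ldots}$ of finite transcendence degree over $F$, put $V(E) := \Omega_{\Phi(E)}/\Omega_F \subset \bar\Omega$.
By Proposition~\ref{proposition:finiteness} and Lemma~\ref{lemma:homogeneous},
\begin{equation}\label{equation:lattice}
  V(E_1E_2) = V(E_1)+V(E_2), \qquad \dim_\Cbb V(E) = \rho \cdot \trdeg(E|F).
\end{equation}
In particular, fields independent over $F$ give direct sums.
We abbreviate
\[ V(u) := V(F\gen{u}), \qquad V := V(t_0), \qquad K := F\gen{t_1,t_2,\ldots}. \]

\subsection{Coordinates}

The following lemma is a form of the von Staudt--von Neumann coordinatization of projective geometries.

\begin{lemma}\label{lemma:coordinates}
  There are an additive map $D : K \to \Hom_\Cbb(V,\bar\Omega)$ and a ring homomorphism $m : K \to \End_\Cbb(V)$ such that:
  \begin{enumerate}
    \item One has $D(u)=0$ for $u \in F$, while $D(u)$ is an isomorphism onto $V(u)$ for $u \notin F$.
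    \item One has $D(uv) = D(u)m(v)+D(v)m(u)$ for all $u,v \in K$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $u \in K$.
  By~\eqref{equation:lattice}, $V(t_0+u)$ is a complement of $V(u)$ in $V \oplus V(u)$.
  So it is the graph of a linear map $D(u) : V \to V(u)$.
  If $u \notin F$, it is also a complement of $V$.
  This gives (1).

  Suppose $u,v$ are independent over $F$.
  The space $V(t_0+u+v) \subset V \oplus V(u) \oplus V(v)$ lies in both $V(t_0+u)+V(v)$ and $V(t_0+v)+V(u)$.
  Its elements therefore have the form $w+D(u)w+D(v)w$, so $D(u+v)=D(u)+D(v)$.
  The same formula is clear if $u$ or $v$ lies in $F$.
  For arbitrary $u,v$, take $z \in K$ transcendental over $F\gen{u,v}$.
  Then
  \[ D(u+v)+D(z) = D(u+v+z) = D(u)+D(v+z) = D(u)+D(v)+D(z), \]
  so $D$ is additive.

  Let $v \in K$, and let $u \in K$ be transcendental over $F\gen{v}$.
  Since $V(uv) \subset V(u) \oplus V(v)$, the $V(u)$-component of $D(uv)$ is $D(u)a(u,v)$ for a unique $a(u,v) \in \End_\Cbb(V)$.
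  If $u,u'$ are independent over $F\gen{v}$, compare the $V(u)$- and $V(u')$-components in
  \[ D((u+u')v) = D(uv)+D(u'v). \]
  This gives $a(u,v)=a(u+u',v)=a(u',v)$.
  Any two choices of $u$ are independent from a common third one, so $m(v) := a(u,v)$ depends only on $v$.

  For $u$ transcendental over $F\gen{v,v'}$, the $V(u)$-component of $D(u(v+v'))$ shows that $m(v+v')=m(v)+m(v')$.
  Formula (2) holds by definition when $u$ is transcendental over $F\gen{v}$.
  Both sides are additive in $u$, so it holds for all $u$.
  Finally, the $V(u)$-component of $D(u \cdot vv') = D(uv \cdot v')$ shows that $m(vv')=m(v)m(v')$, and clearly $m(1)=1$.
\end{proof}

Thus $V$ is a $K$-module via $m$, and $D$ is a derivation over $F$.
We will use this in the form of a chain rule:
\begin{equation}\label{equation:chain}
  du = \textstyle\sum \lambda_i\, du_i \ \text{ in } \Omega^1_{K|F} \quad \Longrightarrow \quad D(u) = \sum D(u_i)\,m(\lambda_i).
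\end{equation}

\subsection{Synchronization along a curve}

For $x \in X(K)$, put
\[ W(x) := \Omega_{F\gen{\phi[x]}}/\Omega_F \subset V(F\gen{x}). \]
Let $C$ be a curve section defined over $K$ and generic over $F$.
Put $E := F\gen{C}$, and fix a nonconstant rational function $u$ on $C$ defined over $E$.
If $x \in C(K)$ is generic over $E$, then $V(E\gen{x}) = V(E) \oplus D(u(x))V$.
Define the $\Cbb$-subspace $L(x) \subset V$ by
\[ V(E)+W(x) = V(E) \oplus D(u(x))L(x). \]
Its dimension is the transcendence degree of $\Phi(E)\gen{\phi[x]}$ over $\Phi(E)$.

\begin{lemma}\label{lemma:one-curve}
  The space $L(x)$ is a $K$-submodule of $V$, and it does not depend on $x$.
\end{lemma}
\begin{proof}
  Let $x,y \in C(K)$ be independent generic points over $E$.
  It suffices to prove that $m(\lambda)L(y) \subset L(x)$ for all $\lambda \in K$, because the roles of $x$ and $y$ can be exchanged and any two generic points are independent from a third.

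  Put $y_1 := y$, and choose $y_2,\ldots,y_d \in C(K)$ so that $x,y_1,\ldots,y_d$ are independent and generic over $E$.
  Map $C$ to $Q_C$ using a base point $x_0 \in C(E)$.
  There are $x_1,\ldots,x_d \in C(K)$ with
  \begin{equation}\label{equation:relation}
    x+x_1+\cdots+x_d = y_1+\cdots+y_d \quad \text{in } Q_C,
  \end{equation}
  and $x,x_1,\ldots,x_d$ are again independent and generic over $E$.
  By \S\ref{subsection:sections}, we have
  \[ \textstyle \sum [y_j] \equiv [x] - [x_0] + \sum_{i=1}^d [x_i] \pmod{B(k)}. \]

  Put $E' := \Phi(E)\gen{\phi[x],\phi[x_1],\ldots,\phi[x_d]}$, and let $\alpha \in U_{E'}$.
  Then $\alpha$ fixes $\sum[y_j]$ modulo $B(k)$.
  Since $C$ has test points defined over $E$, Lemma~\ref{lemma:test} gives $\alpha[y_j] \in B(E)$.
  By Lemma~\ref{lemma:tight}, $\alpha[y]$ lies in the countable set $A(E\gen{y_1,\ldots,y_d})$.
  So $\phi[y] \in A'(E')$, and therefore
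  \begin{equation}\label{equation:span}
    W(y) \subset V(E)+W(x)+W(x_1)+\cdots+W(x_d).
  \end{equation}
  Write $du(y) = \lambda\, du(x) + \sum \lambda_i\, du(x_i)$ in $\Omega^1_{K|E}$.
  Reducing~\eqref{equation:span} modulo $V(E\gen{x_1,\ldots,x_d})$ and using~\eqref{equation:chain}, we find
  \[ m(\lambda)L(y) \subset L(x). \]

  It remains to see which $\lambda$ occur.
  Let $\eta_1,\ldots,\eta_d$ be a basis over $E$ of the invariant forms on $Q_C$, and consider the vector of functions $v := (\eta_i/du)_i$ on $C$.
  It defines a nondegenerate curve in $\Pbb^{d-1}$.
  Differentiating~\eqref{equation:relation} with the $x_i$ held constant gives $v(x)\,du(x) = \sum v(y_j)\,du(y_j)$.
  Hence
  \[ \lambda = \ell(v(x))/\ell(v(y)), \]
  where $\ell$ is a linear form vanishing at $v(y_2),\ldots,v(y_d)$.
  These $d-1$ points span a hyperplane which is generic over $E\gen{x,y}$.
  Since $d \geq 2$, the vectors $v(x)$ and $v(y)$ are not proportional.
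  So $\lambda$ is transcendental over $E\gen{x,y}$.
  By applying automorphisms of $K$ over $E\gen{x,y}$ to our choice of $y_2,\ldots,y_d$, we see that every such transcendental element of $K$ occurs.
  Every element of $K$ is a difference of two of them, which completes the proof.
\end{proof}

We write $L_C$ for this submodule.
By~\eqref{equation:chain}, it does not depend on $u$.

\subsection{Synchronization between curves}

\begin{lemma}\label{lemma:all-curves}
  For every curve section $C$ defined over $K$ and generic over $F$, one has $L_C=V$.
\end{lemma}
\begin{proof}
  Fix a transcendence basis $f_1,\ldots,f_n$ of the function field of $X$ over $k$.
  For $x \in X(K)$ generic over $F$, put
  \[ \widetilde W(x) := \big\{ (w_i)_i \in V^n \ \big| \ \textstyle\sum D(f_i(x))w_i \in W(x) \big\}. \]
  For a tangent vector $\xi$ at $x$ with coordinates $\xi_i := df_i(\xi) \in K$, put
  \[ L(x,\xi) := \big\{ \textstyle\sum m(\xi_i)w_i \ \big| \ (w_i)_i \in \widetilde W(x) \big\}. \]
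  If $x$ is generic on $C$ over $F\gen{C}$ and $\xi \neq 0$ is tangent to $C$, then $L(x,\xi)=L_C$ by~\eqref{equation:chain} and Lemma~\ref{lemma:one-curve}.

  Let $(x,\xi)$ and $(x',\xi')$ represent $K$-points of the projectivized tangent bundle of $X$ which are independent and generic over $F$.
  Our embedding separates subschemes of length four.
  So the variety of pairs of tangent directions at distinct points, together with $n-1$ hyperplanes containing both, is irreducible.
  It dominates both the space of such pairs and the space of tuples of hyperplanes.
  A generic $K$-point of it above the given pair yields a curve section $C$, generic over $F$, on which $x$ and $x'$ are generic points with tangent vectors $\xi$ and $\xi'$.
  Hence $L(x,\xi)=L_C=L(x',\xi')$.
  Any two generic tangent directions are independent from a third.
  So all the $L(x,\xi)$ with $(x,\xi)$ generic, and all the $L_C$, equal one submodule $L$.

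  Using $n$ linearly independent generic vectors $\xi$ at $x$, we find $\widetilde W(x) \subset L^n$.
  By~\eqref{equation:chain}, this gives
  \[ W(x) \subset \textstyle\bigoplus_{i \geq 1} D(t_i)L \]
  for all $x \in X(K)$ generic over $F$.
  The classes of these points span $A(K)$ by~\eqref{equation:moving}.
  So the spaces $W(x)$ span $\Omega_{\Phi(K)}/\Omega_F = \bigoplus_{i \geq 1} D(t_i)V$, and $L=V$.
\end{proof}

\subsection{End of the proof}

\begin{fact}[{Evans--Hrushovski~\cite{EH}}]\label{fact:EH}
  Let $M|F$ be any extension of algebraically closed fields of transcendence degree at least five.
  Every automorphism of the lattice of algebraically closed subextensions of finite transcendence degree is induced by an automorphism $\sigma$ of $M$ with $\sigma F=F$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{theorem:dependence}]
  We first show that $\rho=1$.
  As $F$ is large, $\omega'$ is nonzero on $A'(F) \subset \phi A(K)$.
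  So there is a point $x \in X(K)$, generic over $F$, with $\omega'(\phi[x]) \neq 0$.
  Then $\phi[x]=[y]$ with $y \in Y$ generic over $k$.
  Choose a curve section $C$ over $K$, generic over $F$, on which $x$ is generic over $E := F\gen{C}$.
  By Lemma~\ref{lemma:test}, $[y] \in B'(\Phi(E))$.
  Lemma~\ref{lemma:form}(3), applied to $Y$, now gives $\dim_\Cbb L_C \leq 1$.
  By Lemma~\ref{lemma:all-curves}, $\rho = \dim_\Cbb V = 1$.

  Thus $\Phi$ does not increase transcendence degrees over $F$.
  By Proposition~\ref{proposition:finiteness}, this remains true over any larger stable field.
  The hypotheses on $X$ and $Y$ are symmetric, so after enlarging $F$ the same holds for the map $\Psi$ attached to $\phi^{-1}$.

  Let $E$ have finite transcendence degree over $F$.
  We have $A(E) \subset A(\Psi\Phi(E))$, so $E \subset \Psi\Phi(E)$ by Lemma~\ref{lemma:form}.
  Comparing transcendence degrees gives equality, and likewise $\Phi\Psi(E)=E$.
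  So $\Phi$ is an automorphism of the lattice in Fact~\ref{fact:EH} for $\Cbb|F$, and $\phi A(E)=A'(\Phi(E))$.
  That fact provides $\sigma$.
  The assertion for arbitrary fields $E \supset F$ follows by taking unions.
\end{proof}

\section{Proof of the main theorems}

Call $c \in A_Y$ a \emph{period} of $Y$ if $S_Y+c=S_Y$.
The implication from (2) to (1) in Theorem~\ref{maintheorem:A} is immediate, and the rest is contained in the following statement.

\begin{theorem}\label{theorem:main}
  Let $X$ and $Y$ be as in Theorem~\ref{maintheorem:A}, and let $\phi : (A_X,S_X) \cong (A_Y,S_Y)$ be an isomorphism.
  \begin{enumerate}
    \item There are $\sigma \in \Aut(\Cbb)$ and a Chow isogeny between $X^\sigma$ and $Y$, inducing $\Gamma_* : A_{X^\sigma} \cong A_Y$, such that the image of $\phi - \Gamma_*\sigma_*$ is countable and spanned by periods of $Y$.
    \item If $Y$ is a surface, or if its canonical map is generically finite, then $Y$ has no nonzero periods.
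  \end{enumerate}
\end{theorem}

Take $F$ and $\sigma$ from Theorem~\ref{theorem:dependence}.
Replace $X$ by $X^\sigma$, $\phi$ by $\phi\sigma_*^{-1}$, and $k$ by $F$.
The results of Section~\ref{section:zero-cycles} still apply, and now
\begin{equation}\label{equation:same-fields}
  \phi A(E) = A'(E) \quad \text{for all fields } E.
\end{equation}

\subsection{Galois equivariance}

For $\gamma \in G_k$ and $a \in A$, put $\delta_\gamma(a) := \phi(\gamma a)-\gamma\phi(a)$.
By~\eqref{equation:same-fields}, if $a \in A(E)$, then $\delta_\gamma(a)$ lies in $A'(\gamma E)$ and depends only on $\gamma|_E$.
The first step below is a version of Ziegler's lemma on pairwise independent triples~\cite{Ziegler}.

\begin{lemma}\label{lemma:equivariance}
  One has $\delta_\gamma(a) \in A'(k)$ for all $\gamma \in G_k$ and $a \in A$.
\end{lemma}
\begin{proof}
  First let $C$ be a curve section defined over a field $E$, let $\gamma \in G_E$, and let $p \in \Jac(C)$.
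  We denote the image of $p$ in $A$ by the same letter, and claim that $\delta_\gamma(p) \in A'(E)$.
  Choose $p' \in \Jac(C)$ generic over $E\gen{p,\gamma p}$.
  Without changing $\gamma$ on $E\gen{p}$, we may assume that it fixes $E\gen{p'}$.
  Then $\delta_\gamma(p)=\delta_\gamma(p+p')$.
  This element is defined over both $E\gen{\gamma p}$ and $E\gen{\gamma p+p'}$.
  These fields are independent over $E$, so the claim follows from Lemma~\ref{lemma:definition}.

  By~\eqref{equation:moving}, it suffices to prove the lemma for $a=[x]$ with $x$ generic over $k$.
  We have $\delta_{\gamma'\gamma}(a)=\delta_{\gamma'}(\gamma a)+\gamma'\delta_\gamma(a)$.
  Passing through a third generic point, we may therefore assume that $x$ and $\gamma x$ are independent.
  Let $C$ be a generic curve section through both, and put $E := k\gen{C}$.
  Then $C$ is generic over $k$, and $x$ and $\gamma x$ are generic points of $C$ over $E$.

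  By Bertini's theorem, the preimage of $C$ in any irreducible finite cover of $X$ over $k$ is irreducible.
  In other words, writing $k(x)$ and $E(x)$ for the ordinary function fields, $k\gen{x}$ and $E(x)$ are linearly disjoint over $k(x)$.
  This has two consequences.
  First, $\gamma|_{k\gen{x}}$ extends to an element of $G_E$.
  The claim, applied to $x-x_0$ with $x_0 \in C(E)$, then gives $\delta_\gamma[x] \in A'(E)$.
  Second, $E \cap k\gen{x}$ is an algebraically closed subfield of $k(x)$, so it equals $k$; the same holds for $\gamma x$.
  Since also $\delta_\gamma[x] \in A'(k\gen{\gamma x})$, we conclude that $\delta_\gamma[x] \in A'(k)$.
\end{proof}

\subsection{The isogeny}

\begin{proof}[Proof of Theorem~\ref{theorem:main}(1)]
  Let $x \in X$ be generic over $k$, and write $\phi[x]=[y]$.
  By~\eqref{equation:same-fields} and Lemma~\ref{lemma:form}(1), $k\gen{[y]}=k\gen{x}$.
  So $\dim Y \geq \dim X$, and equality holds by symmetry.
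  It follows that $y$ is generic over $k$ and $k\gen{y}=k\gen{x}$.
  Let $Z$ be a resolution over $k$ of the $k$-locus of $(x,y)$.
  Its projections $p : Z \to X$ and $q : Z \to Y$ are surjective and generically finite.

  Suppose that $\gamma \in G_k$ fixes $x$.
  By Lemma~\ref{lemma:equivariance}, $\gamma[y]=[y]+c$ with $c \in A'(k)$, so $\gamma^j[y]=[y]+jc$ for all $j$.
  The orbit of $y$ under $\gamma$ is finite, so $c=0$.
  Hence the $G_k$-equivariant map
  \[ \Gamma_* := (\deg p)^{-1} q_*p^* : A \to A' \]
  sends $[x]$ to $[y]$.
  By Fact~\ref{fact:mumford}, the relation $\Gamma_*[p(z)]=[q(z)]$ then holds for all $z \in Z$.
  That is, $\Gamma_*p_*=q_*$.

  Put $h := \phi-\Gamma_*$.
  For $\gamma \in G_k$, the element $c := h[\gamma x]$ equals $\delta_\gamma[x]$, so it lies in $A'(k)$.
  Both $[\gamma y]$ and $[\gamma y]+c=\phi[\gamma x]$ are classes of points generic over $k$.
  The conditions $[z]+c \in S'$ and $[z]-c \in S'$ are c-closed and $G_k$-stable, and each holds at a generic point of $Y$.
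  So both hold everywhere, and $c$ is a period.
  The classes $[\gamma x]$ span $A$.
  Thus $h(A)$ lies in the countable set $A'(k)$ and is spanned by periods.

  It remains to show that $\Gamma_*$ is injective, for then $\ker p_*=\ker q_*$.
  Let $\Gamma'_*$ be obtained from $\phi^{-1}$ in the same way.
  The map $\Gamma'_*\Gamma_*-\mathrm{id}$ is $G_k$-equivariant and takes values in $A(k)$.
  So it kills the elements $[\gamma x]-[x]$, and these span the classes of degree zero.
  Since $\Gamma_*$ preserves degrees, it is injective.
\end{proof}

\subsection{Periods}

\begin{proof}[Proof of Theorem~\ref{theorem:main}(2)]
  Let $c$ be a period, and enlarge $k$ so that $c \in A'(k)$.

  Suppose that the canonical map of $Y$ is generically finite.
  Let $y$ be generic over $k$, and choose points $y_j$ with $[y_j]=[y]+jc$ for all integers $j$.
  Every top-degree form defined over $k$ takes the same value at $y_j$ and at $y$.
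  So the $y_j$ are generic and have the same canonical image.
  Hence two of them coincide, and $c=0$.

  Suppose now that $Y$ is a surface, with diagonal $\Delta : Y \to Y \times Y$.
  Every point class $s$ satisfies $\Delta_*s=s \times s$.
  Applying this to $[y]$ and to $[y]+c$ gives
  \[ [y] \times c + c \times [y] = \Delta_*c - c \times c \quad \text{for all } y \in Y. \]
  We work with covariant Chow motives with rational coefficients.
  The morphism
  \[ \Xi := \mathrm{id} \otimes c + c \otimes \mathrm{id} : \mathfrak h(Y) \to \mathfrak h(Y) \otimes \mathfrak h(Y) \]
  is constant on points.
  By the Bloch--Srinivas argument~\cite{BS}, it is a sum of morphisms which factor through the unit motive or through $\mathfrak h(D)(1)$ for a curve $D$.
  The transcendental summand $\mathfrak t$ of $\mathfrak h(Y)$ has no nonzero morphisms to these motives~\cite{KMP}, so $\Xi$ vanishes on $\mathfrak t$.
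  Project the first factor of the target to $\mathfrak t$, and take the partial trace over $\mathfrak t$.
  This gives $e \cdot c+c_{\mathfrak t}=0$, where $e=\dim \HH^2_\tr(Y)>0$ and $c_{\mathfrak t}$ is the component of $c$ in $\mathfrak t$.
  Hence $(e+1)c_{\mathfrak t}=0$, and then $c=0$.
\end{proof}

\subsection{Hodge structures}

\begin{proof}[Proof of Theorem~\ref{maintheorem:B}]
  Replace $X$ by $X^\sigma$, and let $(Z,p,q)$ be a Chow isogeny.
  Clearly $\dim X=\dim Y$.
  Since $\ker p_*=\ker q_*$, the correspondence $\Gamma$ acting as $(\deg p)^{-1}q_*p^*$ satisfies $\Gamma_*p_*=q_*$ on zero-cycles.
  By Fact~\ref{fact:mumford}, $p^*\Gamma^*=q^*$ on holomorphic forms.
  By symmetry,
  \[ p^*\HH^{i,0}(X) = q^*\HH^{i,0}(Y) \quad \text{for all } i. \]
  The maps $p^*$ and $q^*$ are injective morphisms of rational Hodge structures, so $p^*\HH^i_\tr(X)=q^*\HH^i_\tr(Y)$.
  This proves (1).
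  For $i=\dim X$, the displayed space defines a rational map on $Z$ whose image is the canonical image of both $X$ and $Y$, which proves (2).

  Finally, if $p(z)=p(z')$ then $[q(z)]=[q(z')]$, and likewise with $p$ and $q$ exchanged.
  Under the hypothesis of (3), the image of $Z$ in $X \times Y$ therefore has degree one over both factors.
  So it is the graph of a birational map.
\end{proof}

\end{document}
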